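\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\SStab}{SStab}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bQ}{\mathbb Q}
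\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Stable sheaves at the boundary of the movable cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Chern classes of slope-stable sheaves on a K3 surface for
every ample class and every totally irrational nef class. If the nef cone is
round, then at almost every boundary point the optimal Bogomolov--Gieseker
bound is asymptotically twice the classical bound of Mukai. We also answer the
questions of Greb, Kebekus and Peternell on openness of stability, and construct
a bundle whose semistabilising boundary classes form the Apollonian gasket.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a complex projective manifold $X$, every movable curve class $\alpha$ defines
a slope
$$
\mu_\alpha(\sE) := \frac{c_1(\sE)\cdot\alpha}{\rank\sE},
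$$
and with it a notion of stability for torsion-free sheaves. In birational
geometry one has to allow classes on the boundary of the movable cone $\Mov(X)$.
Building on \cite{CP11}, Greb, Kebekus and Peternell showed in \cite{GKP16} that
the formal theory survives there. Harder--Narasimhan filtrations exist,
reflexive tensor products preserve semistability, and a semistable sheaf of rank
$r$ on a surface satisfies the Bogomolov--Gieseker inequality
$$
\delta(\sE) := \frac{2r\cdot c_2(\sE)-(r-1)\cdot c_1(\sE)^2}{2r^2}\ \geq\ 0 .
$$

These results suggest that boundary classes behave like ample ones. They leave
two basic problems open. The first is to decide which Chern classes belong to
$\alpha$-stable sheaves. The second is to decide whether an $\alpha$-stable sheaf
remains stable when $\alpha$ is perturbed.

We solve the first problem for totally irrational classes on K3 surfaces. For
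the second, we give criteria in all dimensions as well as counterexamples. In
both problems the boundary differs from the interior, for arithmetic reasons.

\subsection{Outline of the paper}

Section~\ref{sec:basics} fixes notation and recalls what we need from
\cite{GKP16}. The remaining sections treat the following topics.

\subsubsection{Openness of stability}

Write $\Stab(\sE)$ for the set of movable classes that make $\sE$ stable. It is
asked in \cite[Question~3.6]{GKP16} whether this set can fail to be open in
$\Mov(X)$, and which conditions guarantee openness. For rational polyhedral
subcones, a form of openness follows from work of Neumann, see
\cite[Lem.~3.3.3]{Neu10} and \cite[Sect.~3]{JLR26}. In Section~\ref{sec:open} we
prove openness at all classes of positive volume, and a weak form of openness at
a residual set of boundary classes. On an elliptic surface with a section and
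$\chi(\sO_X)>0$, openness at the fibre class holds if and only if the
Mordell--Weil group is finite. It therefore fails already for an integral,
semiample class on a rational surface.

\subsubsection{Existence of stable sheaves on K3 surfaces}

In Section~\ref{sec:K3} we attach an explicit arrangement of hyperplanes to each
Mukai vector $v$. Theorem~\ref{thm:regions} identifies the regions into which it
cuts the ample cone with the maximal sets of ample classes that stabilise a
single sheaf of Mukai vector $v$. This gives a necessary and sufficient
existence criterion for all ample classes and all totally irrational nef
classes, Corollary~\ref{cor:exist}.

For general ample classes the criterion is due to Mukai and Yoshioka,
\cite{Muk87, Yos99}, and we use their results. Special ample classes are studied
in \cite{Zow12}, and the walls of rigid bundles in \cite{LL23}. Our dimension
count refines the one by which Yoshioka compares polarisations when $v^2$ is
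large, \cite{Yos13}. The numerical conditions that define the arrangement are
modelled on Bayer and Macr\`i's classification of totally semistable walls for
Bridgeland stability, \cite[Thm.~5.7]{BM14}.

\subsubsection{Bogomolov--Gieseker inequalities}

Mukai's inequality says that a stable sheaf of rank $r$ on a K3 surface has
$\delta\geq 1-1/r^2$. For general ample classes this is essentially optimal:
every class $\nu\in\NS(X)_\bQ$ with denominator $r$ equals $c_1/\rank$ for a
stable sheaf with $\delta<1+1/r$. Our main result says that at almost every
boundary class, the constant $1$ must be replaced by $2$.

\begin{thm}[Bogomolov--Gieseker inequality at the boundary
= Theorem~\ref{thm:BG}]
Let $X$ be a projective K3 surface of Picard number at least three, without
smooth rational curves. Then the following holds for Lebesgue-almost every class
$\alpha$ on the boundary of $\Mov(X)$.
\begin{enumerate}
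\item Given $\eps>0$, there is a finite set $\Sigma_\eps\subset\NS(X)_\bQ/\NS(X)$,
independent of $\alpha$, such that every $\alpha$-semistable sheaf $\sE$ with
$c_1(\sE)/\rank\sE\notin\Sigma_\eps$ satisfies
$$
\delta(\sE)>2-\eps .
$$
\item All triples $(r,c_1,c_2)$ with $r\geq2$ and $\delta\geq 2$ are realised by
$\alpha$-stable sheaves.
\end{enumerate}
\end{thm}

As a consequence, such a class admits only finitely many stable rigid bundles,
up to twist. We also show that the supremum of the slopes of subsheaves of
smaller rank is not attained for any $\alpha$-stable sheaf of rank at least two.
This settles the problem raised in \cite[Rem.~3.12]{GKP16}.

\subsubsection{The Apollonian gasket}

A sheaf that violates the stronger inequality can still be stable for a null set
of boundary classes. Section~\ref{sec:gasket} computes this set in one case.

\begin{thm}[Apollonian bundle = Theorem~\ref{thm:gasket}]
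There exist a K3 surface of Picard number four with round nef cone and a bundle
$\sE$ of rank two such that the boundary rays for which $\sE$ is semistable form
the Apollonian gasket. The bundle is stable precisely at those points of the
gasket that lie on none of its circles.
\end{thm}

Baragar found the gasket in the boundary of the ample cone of a K3 surface,
where the circles come from smooth rational curves, \cite{Bar17}. Our surface has
no such curves, and the circles come from subsheaves of $\sE$.

\begin{rem}[Scope of the results]
The existence criterion and the stronger inequality are proved for K3 surfaces
only. We obtain no analogue in higher dimensions. Even on a K3 surface, we do not
decide existence for non-ample nef classes that are orthogonal to a non-zero
divisor class.
\end{rem}

\subsection{Global assumptions}

All varieties are smooth, complex and projective, of dimension at least two.
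Sheaves are coherent. Stability and semistability refer to slopes unless
Gieseker stability is named, and include torsion-freeness. We fix norms on the
spaces of numerical classes.

\section{Stabilising classes}\label{sec:basics}

\subsection{Notation and known results}

A class in $N_1(X)_\bR$ is \emph{movable} if it is non-negative on all effective
divisors. On a surface, $\Mov(X)$ is the nef cone, and its interior is the ample
cone $\Amp(X)$. For a torsion-free sheaf $\sE\neq0$, set
$\nu(\sE):=c_1(\sE)/\rank\sE\in N^1(X)_\bQ$ and
$$
W(\sE):=\{\nu(\sE)-\nu(\sF)\mid 0\neq\sF\subset\sE,\ \rank\sF<\rank\sE\}.
$$
The classes for which $\sE$ is stable or semistable form the convex sets
\begin{align*}
\Stab(\sE)&=\{\alpha\in\Mov(X)\mid \alpha\cdot w>0\text{ for all }w\in W(\sE)\},\\
\SStab(\sE)&=\{\alpha\in\Mov(X)\mid \alpha\cdot w\geq0\text{ for all }w\in W(\sE)\}.
\end{align*}
The second set is closed. The open segment between a point of $\Stab(\sE)$ and a
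point of $\SStab(\sE)$ lies in $\Stab(\sE)$.

\begin{fact}[{\cite[Thms.~2.30, 3.3, 3.4]{GKP16}}]\label{fact:GKP}
Let $\sE$ be torsion-free, and let $h$ be an interior point of $\Mov(X)$.
\begin{enumerate}
\item Only finitely many $w\in W(\sE)$ satisfy $h\cdot w\leq0$.
\item If $h\in\Stab(\sE)$, then $\Stab(\sE)$ is a neighbourhood of $h$.
\item If $\alpha\in\Stab(\sE)$, then $\alpha+th\in\Stab(\sE)$ for all small $t>0$.
\end{enumerate}
\end{fact}

\subsection{Elementary properties}

If $\sE$ is torsion-free of rank $r$, choose a divisor $A$ and an embedding
$\sE\subset\sO_X(A)^{\oplus r}$. The determinant of a subsheaf of rank $k$ then
maps non-trivially to $\sO_X(kA)$. Every $w\in W(\sE)$ is thus of the form
\begin{equation}\label{eq:w}
w=\nu(\sE)-A+\tfrac1k D,\qquad 1\leq k<r,\quad D\text{ an effective integral divisor.}
\end{equation}
The next lemma is an immediate consequence.

\begin{lem}[Perturbation by movable classes]\label{lem:perturb}
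Assume that $\alpha$ is movable and that $\inf_{w\in W(\sE)}\alpha\cdot w>0$. Then
there is a number $e>0$ such that $\lambda\alpha+\gamma\in\Stab(\sE)$ for all
$\lambda\geq\frac12$ and all $\gamma\in\Mov(X)$ with $\|\gamma\|<e$. \qed
\end{lem}

\begin{lem}[Countability]\label{lem:count}
As $\sE$ runs through all torsion-free sheaves on $X$, only countably many sets
$W(\sE)$ occur.
\end{lem}

\begin{proof}
Choose a countable, algebraically closed field $k\subset\bC$ over which $X$ and
generators of its N\'eron--Severi group are defined. Each $\sE$ comes from a sheaf
$\sE_K$ on $X_K$, where $K\subset\bC$ is algebraically closed and of finite
transcendence degree over $k$. Any quotient of $\sE$ spreads out to a flat family
of quotients of $\sE_K$ over a $K$-variety. Specialising to a closed point gives
$W(\sE)=W(\sE_K)$. Up to isomorphism over $k$, there are only countably many pairs
$(K,\sE_K)$.
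\end{proof}

\section{Openness of stability}\label{sec:open}

We say that \emph{stability is open at} $\alpha\in\Mov(X)$ if $\Stab(\sE)$ is a
neighbourhood of $\alpha$ in $\Mov(X)$ for every $\alpha$-stable sheaf $\sE$.

\begin{thm}[Openness at classes of positive volume]\label{thm:vol}
Assume that $\alpha\in\Mov(X)$ is positive on every non-zero class in the closed
cone of movable divisors. Then stability is open at $\alpha$.
\end{thm}

\begin{rem}
By work of Lehmann and Xiao, \cite[Sect.~3]{LX19}, these are the movable classes
on which their volume function $\mathfrak M$ is positive. Equivalently, they are
the positive products $\langle L^{\dim X-1}\rangle$ of big divisor classes $L$.
\end{rem}

For the next statement, fix an ample divisor $H$ and consider the compact convex
set $Q:=\{\beta\in\Mov(X)\mid\beta\cdot H=1\}$, with relative boundary $\partial Q$.

\begin{thm}[Weak openness at most boundary classes]\label{thm:baire}
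There is a countable intersection $G$ of dense open subsets of $\partial Q$ with
the following property. If $\alpha\in G$ and if $\sE$ is any $\alpha$-stable sheaf,
then $\SStab(\sE)$ is a neighbourhood of $\alpha$ in $\Mov(X)$.
\end{thm}

One cannot replace $\SStab$ by $\Stab$ here, see Remark~\ref{rem:tangent}. At
special classes, even the weak form fails.

\begin{thm}[Openness and the Mordell--Weil group]\label{thm:ell}
Let $f:X\to B$ be a relatively minimal elliptic surface with a section $\sigma$ and
with $\chi:=\chi(\sO_X)>0$. Let $F$ be the class of a fibre.
\begin{enumerate}
\item If the Mordell--Weil group of $f$ is finite, then stability is open at $F$.
\item If it is infinite, then there is an $F$-stable bundle $\sE$ of rank two such
that $F$ is a limit of ample classes for which $\sE$ is not semistable.
\end{enumerate}
\end{thm}

The second case includes the blow-up of $\mathbb P^2$ in the base points of a
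general pencil of cubics.

\subsection{Proof of Theorem~\ref*{thm:vol}}

Write $\deg D:=D\cdot H^{\dim X-1}$. On the pseudo-effective cone, this function is
comparable to the norm. We claim that there is a number $c>0$ such that every
prime divisor $D$ satisfies
\begin{equation}\label{eq:prime}
\alpha\cdot D=0\quad\text{or}\quad\alpha\cdot D\geq c\cdot\deg D .
\end{equation}
Otherwise there are pairwise distinct prime divisors $D_i$ such that
$D_i/\deg D_i$ converges to a class $M\neq0$ with $\alpha\cdot M=0$. If $\Gamma$ is
any prime divisor, Nakayama's asymptotic multiplicity $\sigma_\Gamma$ vanishes on
all $D_i\neq\Gamma$. Since $\sigma_\Gamma$ is lower semicontinuous on the
pseudo-effective cone, \cite[III.1.7]{Nak04}, it vanishes on $M$. A class on which
all $\sigma_\Gamma$ vanish lies in the closed cone of movable divisors,
\cite[III.1.14]{Nak04}. This contradicts the assumption and proves the claim.

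Let $\sE$ be $\alpha$-stable, without loss of generality of rank at least two. By
\eqref{eq:prime}, the function $D\mapsto\alpha\cdot D$ on effective integral divisors
takes only finitely many values below any given bound. By \eqref{eq:w}, the
infimum of $\alpha$ on $W(\sE)$ is therefore attained. It is thus positive, and
Lemma~\ref{lem:perturb} gives a number $e$.

Choose $0<\eps<\frac12$ with $\eps\|\alpha\|<e/2$. If $\beta\in\Mov(X)$ is close
enough to $\alpha$, then $|(\beta-\alpha)\cdot D|\leq\eps c\cdot\deg D$ for all
effective $D$, and $\gamma:=\beta-(1-\eps)\alpha$ has norm less than $e$. In both
cases of \eqref{eq:prime} we find $\gamma\cdot D\geq0$, so $\gamma$ is movable. It
follows that $\beta=(1-\eps)\alpha+\gamma\in\Stab(\sE)$. \qed

\subsection{Proof of Theorem~\ref*{thm:baire}}

Each set $\SStab(\sE)\cap\partial Q$ is closed, so its frontier in $\partial Q$ is
closed and nowhere dense. By Lemma~\ref{lem:count}, there are only countably many
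such frontiers. Let $G$ be the complement of their union.

If $\alpha\in G\cap\Stab(\sE)$, then $\SStab(\sE)$ contains a neighbourhood $U$ of
$\alpha$ in $\partial Q$. By Fact~\ref{fact:GKP}, it also contains a point $h$ in the
relative interior of $Q$. The segments from $h$ to the points of $U$ fill a
neighbourhood of $\alpha$ in $Q$, and lie in $\SStab(\sE)$ by convexity. \qed

\subsection{Proof of Theorem~\ref*{thm:ell}}

\subsubsection*{Step 1: Finite Mordell--Weil group}

By the Shioda--Tate formula, the components of the fibres span the hyperplane
$F^\perp\subset N^1(X)_\bR$. The classes $\eta$ with $\eta\cdot F=1$ that are
non-negative on all fibre components therefore form a compact polytope modulo
$\bR F$. Lift its vertices to classes $\eta_1,\dots,\eta_m$. For $a\gg0$ the class
$\eta_j+aF$ is big, and hence negative on at most finitely many curves. These
curves are horizontal. After increasing $a$ and changing the lifts, we may thus
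assume that all $\eta_j$ are nef.

A nef class $\beta$ is either a multiple of $F$, or of the form $\lambda F+s\eta$,
with $s=\beta\cdot F>0$ and $\eta$ in the convex hull of the $\eta_j$. As $\beta\to F$
we have $s\to0$, and hence $\lambda\to1$. Since $F$ is integral, it takes a discrete
set of values on $W(\sE)$. Lemma~\ref{lem:perturb} therefore applies to every
$F$-stable sheaf $\sE$, and proves the first assertion.

\subsubsection*{Step 2: Construction of the bundle}

Assume from now on that the Mordell--Weil group is infinite. We use a standard
bundle of fibre degree one, cf.~\cite[Ch.~8]{Fri98}. Let $g$ be the genus of $B$.
Recall that $\sigma^2=-\chi$, that $K_X\equiv(2g-2+\chi)F$, and that
$\sN:=R^1f_*\sO_X$ is a line bundle of degree $-\chi$. Since $f_*\sO_X(-\sigma)=0$
and $R^1f_*\sO_X(-\sigma)\cong\sN$, we have
$\Ext^1(\sO_X(\sigma)\otimes f^*\sN,\sO_X)\cong H^0(B,\sO_B)$. The section $1$ defines
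an extension
$$
0\to\sO_X\to\sE\to\sO_X(\sigma)\otimes f^*\sN\to0
$$
that does not split on the general fibre. There, $\sE$ is stable of degree one. It
follows that $\sE$ is $F$-stable. We have $c_2(\sE)=0$, and
$x:=c_1(\sE)\equiv\sigma-\chi F$ has $x^2=-3\chi$. The class $\sigma+\chi F$ is nef and
has intersection number $-\chi$ with $x$. We can therefore choose an ample class
$\beta$ with $\beta\cdot x<0$.

\subsubsection*{Step 3: Destabilising subsheaves}

Let $\tau$ be the translation by a section of infinite order. Passing to a power,
assume that $\tau$ acts trivially modulo $2$ on the lattice of numerical divisor
classes. Let $x_n$, $\beta_n$ and $\sigma_n$ be the pull-backs of $x$, $\beta$ and
$\sigma$ under $\tau^n$. Choose line bundles $\sL_n$ with $x-2c_1(\sL_n)\equiv x_n$.

The bundle $\sE\otimes\sL_n^*$ has $c_1\equiv x_n$ and $c_2=(x_n^2-x^2)/4=0$. Its
Euler characteristic is
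$$
2\chi+\tfrac12\,x_n\cdot(x_n-K_X)=1-g .
$$
On the general fibre it is stable of degree one. Hence
$\sM_n:=f_*(\sE\otimes\sL_n^*)$ is a line bundle, and $R^1f_*(\sE\otimes\sL_n^*)$ is
torsion. The Leray spectral sequence gives $d_n:=\deg\sM_n\geq0$. The subsheaf
$\sL_n\otimes f^*\sM_n\subset\sE$ contributes the class $w_n=\frac12x_n-d_nF$ to
$W(\sE)$, and
$$
\beta_n\cdot w_n\leq\tfrac12\,\beta_n\cdot x_n=\tfrac12\,\beta\cdot x<0 .
$$
So $\sE$ is not $\beta_n$-semistable.

\subsubsection*{Step 4: Conclusion}

The numbers $\beta_n^2>0$, $\beta_n\cdot\sigma_n$ and $\sigma_n^2<0$ do not depend on
$n$. If a subsequence of the $\beta_n$ were bounded, the Hodge index theorem would
bound the corresponding classes $\sigma_n$. This is impossible, because distinct
negative curves have distinct classes. Thus $\|\beta_n\|\to\infty$. Since
$\beta_n\cdot F$ is constant, every accumulation point of $\beta_n/\|\beta_n\|$ is nef
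and orthogonal to $F$, and hence a positive multiple of $F$. \qed

\section{Existence of stable sheaves on K3 surfaces}\label{sec:K3}

In this section, $X$ is any projective K3 surface. A \emph{Mukai vector} is a triple
$v=(r,c,s)\in\bZ\oplus\NS(X)\oplus\bZ$. The Mukai pairing is the even bilinear form
with $v^2=c^2-2rs$. A sheaf has Mukai vector
$v(\sE)=\operatorname{ch}(\sE)\sqrt{\operatorname{td}X}$, and
$\chi(\sA,\sE)=-\langle v(\sA),v(\sE)\rangle$. If $r>0$, set $\nu(v):=c/r$ and
$\delta(v):=1+v^2/(2r^2)$. This agrees with our notation for sheaves. For vectors
$u$ and $v$ of positive ranks $r'$ and $r$, a direct computation gives
\begin{equation}\label{eq:pair}
\begin{aligned}
\langle u,v\rangle
&=\frac{r'}{2r}\,v^2+\frac{r}{2r'}\,u^2-\frac{rr'}{2}\bigl(\nu(v)-\nu(u)\bigr)^2\\
&=rr'\Bigl(\delta(u)+\delta(v)-2-\tfrac12\bigl(\nu(v)-\nu(u)\bigr)^2\Bigr).
\end{aligned}
\end{equation}

\begin{defn}[Obstructing vectors and regions]\label{def:obs}
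A Mukai vector $v$ of rank $r\geq2$ is \emph{admissible} if $v^2\geq-2$, and if $v$ is
primitive in case $v^2=0$. A vector $u$ with $0<\rank u<r$ \emph{obstructs} $v$ if the
class $\xi_u:=\nu(v)-\nu(u)$ is zero or has negative square, and if one of the
following holds.
\begin{enumerate}
\item We have $u^2\geq-2$ and $\langle u,v\rangle<0$.
\item We have $u^2=0$, $\langle u,v\rangle=1$ and $v^2>0$.
\end{enumerate}
The \emph{regions} of an admissible vector $v$ are the connected components of
$$
\Amp(X)\setminus\bigcup_{u\text{ obstructs }v}\xi_u^\perp .
$$
\end{defn}

By \eqref{eq:pair}, the classes $\xi_u$ have bounded squares, and their denominators
are bounded as well. The hyperplanes they define are therefore locally finite in
$\Amp(X)$, and the regions are open convex cones. If some $\xi_u$ is zero, there are
no regions.

\begin{thm}[Regions of stability]\label{thm:regions}
Let $v$ be a Mukai vector of rank at least two.
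\begin{enumerate}
\item If $\sE$ is torsion-free with $v(\sE)=v$ and $\Stab(\sE)\neq\emptyset$, then $v$ is
admissible and has a region $R$ with $\Stab(\sE)\cap\Amp(X)\subseteq R$ and
$\SStab(\sE)\subseteq\overline R$.
\item If $v$ is admissible and $R$ is any of its regions, then there is a torsion-free
sheaf $\sE$ with $v(\sE)=v$, $\Stab(\sE)\cap\Amp(X)=R$ and $\SStab(\sE)=\overline R$.
\end{enumerate}
\end{thm}

Call a real class \emph{totally irrational} if it is not orthogonal to any non-zero
element of $\NS(X)$. For the sheaves in the second assertion, $W(\sE)$ consists of
non-zero rational classes. They are therefore stable at all totally irrational points
of $\overline R$.

\begin{cor}[Existence of stable sheaves]\label{cor:exist}
Let $v$ be a Mukai vector of rank at least two. If $\alpha$ is ample, an
$\alpha$-stable sheaf with Mukai vector $v$ exists if and only if $v$ is admissible and
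$\alpha$ lies in one of its regions. If $\alpha$ is nef and totally irrational, such a
sheaf exists if and only if $v$ is admissible and $\alpha$ lies in the closure of one of
its regions. \qed
\end{cor}

There are often infinitely many regions, and their closures need not cover the
boundary of the nef cone. The results of Section~\ref{sec:BG} come from this
observation.

\subsection{Preparation for the proof of Theorem~\ref*{thm:regions}}

Let $v$ have rank $r>0$. An ample class is \emph{$v$-general} if it is not orthogonal
to any $\xi\in\NS(X)$ with $-r^4\delta(v)/2\leq\xi^2<0$. This excludes a locally finite
set of hyperplanes. If $\beta$ is a real ample class and $H$ is a $v$-general class
close enough to $\beta$, then all $H$-semistable sheaves with Mukai vector $v$ are
$\beta$-semistable. We refer to \cite[Sect.~4.C]{HL10} for these facts, and to
\cite[Thm.~5.1]{GKP16} for the Bogomolov--Gieseker inequality at real classes.

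\begin{fact}[{Mukai, Yoshioka; \cite[Sects.~0--3]{Yos99}, \cite[Lem.~4]{Yos13}}]
\label{fact:Y}
Let $v=(r,c,s)$ be a Mukai vector with $r>0$, and let $H$ be rational and $v$-general.
Write $v=l\cdot v_0$ with $l>0$ and $v_0$ primitive, and let $k$ be the divisibility of
$(r,c)$.
\begin{enumerate}
\item Gieseker $H$-semistable sheaves with Mukai vector $v$ exist if and only if
$v_0^2\geq-2$. Their moduli stack then has dimension $v^2+e(v)$, where $e(v):=1$, $l$
or $l^2$ according as $v^2$ is positive, zero or negative.
\item If an $H$-stable sheaf with Mukai vector $v$ exists, then $v^2\geq-2$, and $l=1$
in case $v^2=0$. Conversely, these conditions imply existence, except when $k\geq2$,
$v^2<2k^2$, and some vector $u=(r/k,c/k,s')$ has $u^2=-2$. The stack of $H$-stable
sheaves is smooth of dimension $v^2+1$.
\end{enumerate}
\end{fact}

Now let $v=v_1+\dots+v_m$ be a sum of vectors of positive rank, and let $H$ be rational
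and general for all $v_i$. Write $\mathcal F_H(v_\bullet)$ for the stack of sheaves whose
Harder--Narasimhan factors for Gieseker $H$-stability have Mukai vectors
$v_1,\dots,v_m$. There are no non-zero maps from earlier factors to later ones, so by
Serre duality the groups $\Ext^2$ in the opposite direction vanish. As in
\cite[Lem.~5.2]{Yos99}, it follows that
$$
\dim\mathcal F_H(v_\bullet)\leq\sum_i\bigl(v_i^2+e(v_i)\bigr)
+\sum_{i<j}\langle v_i,v_j\rangle
=\frac12\Bigl(v^2+\sum_i\bigl(v_i^2+2e(v_i)\bigr)\Bigr).
$$
In particular, $\dim\mathcal F_H(v_\bullet)\geq v^2+1$ is possible only if
\begin{equation}\label{eq:dense}
v^2+2\leq\sum_i\bigl(v_i^2+2e(v_i)\bigr).
\end{equation}

\begin{lem}[Loss of semistability]\label{lem:loss}
Let $\sE$ be torsion-free with Mukai vector $v$, and let $H_0$ and $H_1$ be rational and
$v$-general. Assume that $\sE$ is $H_0$-semistable but not $H_1$-semistable. Then the
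segment $[H_0,H_1]$ contains a class $\beta$ and a rational class $H$ such that
$\sE\in\mathcal F_H(v_1,\dots,v_m)$, where $m\geq2$, where $H$ is general for all $v_i$,
and where $\beta\cdot\nu(v_i)=\beta\cdot\nu(v)$ for all $i$.
\end{lem}

\begin{proof}
Let $\beta$ be the last point of the segment at which $\sE$ is semistable. If
$H\in(\beta,H_1]$ and $w\in W(\sE)$ satisfy $H\cdot w\leq0$, then $H_1\cdot w\leq0$,
because $\beta\cdot w\geq0$. By Fact~\ref{fact:GKP}, this leaves finitely many classes
$w$. For $H$ close to $\beta$, the inequality $H\cdot w\leq0$ therefore forces
$\beta\cdot w=0$. All but finitely many points of the segment are $v$-general, so we
can choose such an $H$ rational and $v$-general.

The non-zero members of the Harder--Narasimhan filtration for Gieseker $H$-stability
have $H$-slope at least $\mu_H(\sE)$. They thus have the same $\beta$-slope as $\sE$, and
so do the factors. Let $r_i$ be the rank of $v_i$. Expanding $v^2$ with
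\eqref{eq:pair}, we find
\begin{equation}\label{eq:delta}
r\cdot\delta(v)=\sum_ir_i\cdot\delta(v_i)
-\frac1{2r}\sum_{i<j}r_ir_j\bigl(\nu(v_i)-\nu(v_j)\bigr)^2 .
\end{equation}
The squares are non-positive by the Hodge index theorem, and $\delta(v_i)\geq0$ by the
Bogomolov--Gieseker inequality. It follows that $r_i^4\delta(v_i)\leq r^4\delta(v)$, so
$H$ is $v_i$-general.
\end{proof}

\begin{lem}[Large strata come from obstructing vectors]\label{lem:num}
Let $v$ be admissible, and write $v=v_1+\dots+v_m$ with $m\geq2$ and $v_i=l_i u_i$. Assume
that $l_i>0$, that the $u_i$ are primitive of positive rank, and that $u_i^2\geq-2$.
Assume further that \eqref{eq:dense} holds, and that
$\beta\cdot\nu(v_i)=\beta\cdot\nu(v)$ for an ample class $\beta$ and all $i$. Then one of
the $u_i$ obstructs $v$.
\end{lem}

\begin{proof}
Let $I_+$ and $I_0$ be the sets of indices with $v_i^2>0$ and $v_i^2=0$, respectively.
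The remaining indices contribute zero to \eqref{eq:dense}, which thus reads
\begin{equation}\label{eq:dense2}
v^2+2\leq\sum_{i\in I_+}(v_i^2+2)+2\sum_{i\in I_0}l_i .
\end{equation}
By the Hodge index theorem, each class $\nu(v)-\nu(v_i)$ is zero or has negative square.
Suppose that no $u_i$ obstructs $v$. Then $\langle v_i,v\rangle\geq0$ for all $i$, and
$v^2=\sum\langle v_i,v\rangle\geq0$.

If $v^2=0$, then all numbers $\langle v_i,v\rangle$ vanish. For $i\in I_+\cup I_0$,
Equation~\eqref{eq:pair} then gives $v_i^2=0$ and $\nu(v_i)=\nu(v)$. So $v_i$ is
proportional to $v$ and has smaller rank, which is impossible since $v$ is primitive.
The set $I_+\cup I_0$ is therefore empty, contradicting \eqref{eq:dense2}.

Assume now that $v^2>0$. For $i\in I_0$, Equation~\eqref{eq:pair} gives
$\langle u_i,v\rangle>0$. The value $1$ is excluded, so $\langle v_i,v\rangle\geq2l_i$.
Inserting $v^2=\sum\langle v_i,v\rangle$ into \eqref{eq:dense2}, we obtain
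\begin{equation}\label{eq:dense3}
\sum_{i\in I_+}\bigl(\langle v_i,v\rangle-v_i^2-2\bigr)\leq-2 .
\end{equation}
In particular, $I_+\neq\emptyset$. Write $|v|:=\sqrt{v^2}$. For $i\in I_+$,
Equation~\eqref{eq:pair} and the inequality of arithmetic and geometric means give
$\langle v_i,v\rangle\geq|v_i|\cdot|v|$. Summing up, we find
$|v|\geq\sum_{i\in I_+}|v_i|$.

If $I_+$ has at least two elements, then for every $i\in I_+$ we can choose a different
$j\in I_+$, and obtain
$$
\langle v_i,v\rangle\geq v_i^2+|v_i|\cdot|v_j|\geq v_i^2+2 .
$$
This contradicts \eqref{eq:dense3}. If $I_+=\{i\}$, then \eqref{eq:dense3} says that
$\langle v_i,v\rangle\leq v_i^2$. On the other hand, $v^2\geq v_i^2$ and
$r_i:=\rank v_i<r$, so that \eqref{eq:pair} yields
$$
\langle v_i,v\rangle\geq\Bigl(\frac{r_i}{2r}+\frac r{2r_i}\Bigr)v_i^2>v_i^2 .
$$
This is again a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:regions}}

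\subsubsection*{Step 1: No sheaf is stable on an obstructing hyperplane}

Let $u$ obstruct $v$, and let $\beta\in\xi_u^\perp$ be ample. Suppose that $\sE$ is
$\beta$-stable with $v(\sE)=v$. Choose a rational, $u$-general class $H$ close to $\beta$.
By Fact~\ref{fact:Y}, there are Gieseker $H$-semistable sheaves $\sA$ with $v(\sA)=u$.
Each of them is $\beta$-semistable, with the same $\beta$-slope as $\sE$ and with smaller
rank. Stability of $\sE$ thus gives $\Hom(\sA,\sE)=\Hom(\sE,\sA)=0$. By Serre duality,
$$
\Ext^2(\sA,\sE)=0\quad\text{and}\quad\dim\Ext^1(\sA,\sE)=\langle u,v\rangle .
$$
This rules out the first case of Definition~\ref{def:obs}.

In the second case, $u$ is primitive and isotropic. The sheaves $\sA$ are then
parametrised by a K3 surface $Y$, and a universal family exists because
$\langle u,v\rangle=1$, \cite{Muk87}, \cite[Thm.~4.6.5]{HL10}. This family induces an
equivalence $D^b(Y)\cong D^b(X)$, \cite[Prop.~10.25]{Huy06}. Up to shift, the complex on
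$Y$ that corresponds to $\sE$ has derived fibre $R\Hom(\sA,\sE)\cong\bC[-1]$ at every
point $[\sA]$. It is therefore a shifted line bundle, and
$\Ext^1(\sE,\sE)\cong H^1(Y,\sO_Y)=0$. This contradicts
$\dim\Ext^1(\sE,\sE)=v^2+2>0$.

\subsubsection*{Step 2: Proof of the first assertion}

If $\Stab(\sE)\neq\emptyset$, Fact~\ref{fact:GKP} shows that $\Stab(\sE)\cap\Amp(X)$ is
open and not empty. It contains a rational, $v$-general class, so $v$ is admissible by
Fact~\ref{fact:Y}. It is convex, so by Step~1 it lies in a single region $R$. Every point
of $\SStab(\sE)$ is an endpoint of an open segment in $\Stab(\sE)\cap\Amp(X)$, and hence
lies in $\overline R$.

\subsubsection*{Step 3: Proof of the second assertion}

Choose a rational, $v$-general class $H_0\in R$. In the exceptional case of
Fact~\ref{fact:Y}, the vector $u$ has $\xi_u=0$ and $\langle u,v\rangle=v^2/(2k)-k<0$, so
that $v$ has no regions. We are therefore not in this case. The stack $\mathcal M$ of
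$H_0$-stable sheaves with Mukai vector $v$ is thus non-empty, of dimension $v^2+1$.

Consider a sheaf in $\mathcal M$ that is not semistable for some class in $R$. It is then
not semistable for some rational, $v$-general $H_1\in R$, and Lemma~\ref{lem:loss} places
it in a stack $\mathcal F_H(v_\bullet)$. By Fact~\ref{fact:Y}, we can write $v_i=l_iu_i$
with $u_i$ primitive and $u_i^2\geq-2$. The class $\beta$ of Lemma~\ref{lem:loss} lies in
$R$ and in all the spaces $\xi_{u_i}^\perp$, so no $u_i$ obstructs $v$. By
Lemma~\ref{lem:num}, Inequality~\eqref{eq:dense} fails, and
$\dim\mathcal F_H(v_\bullet)\leq v^2$.

There are only countably many pairs $(H,v_\bullet)$, and $\mathcal M$ is not a countable
union of constructible subsets of smaller dimension. Some $\sE\in\mathcal M$ is therefore
semistable on all of $R$, and hence on $\overline R$. Since $\sE$ is $H_0$-stable and $R$ is
open and convex, $\sE$ is stable on $R$. Step~2 gives the reverse inclusions. \qed

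\section{Bogomolov--Gieseker inequalities}\label{sec:BG}

\begin{setting}\label{set:round}
Let $X$ be a projective K3 surface of Picard number $\rho\geq3$ without smooth rational
curves. Then $\Amp(X)$ is a component of $\{\beta^2>0\}$, and
$\bH:=\{\beta\in\Amp(X)\mid\beta^2=1\}$ is hyperbolic space of dimension $\rho-1$. Its
sphere at infinity is the set of rays in the boundary of $\Mov(X)$. Let $\Gamma_r$ be the
group of isometries of $\NS(X)$ that preserve $\Amp(X)$ and act trivially modulo $r$. This
is an arithmetic group, and $\Gamma_r\backslash\bH$ has finite volume.
\end{setting}

\begin{defn}[Generic boundary classes]
In Setting~\ref{set:round}, a class $\alpha$ on the boundary of $\Mov(X)$ is
\emph{generic} if it is totally irrational, and if for every $r$ the tangent vectors of
every geodesic ray ending at $\alpha$ have dense image in $\Gamma_r\backslash T^1\bH$.
\end{defn}

\begin{rem}[Almost all boundary classes are generic]
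The geodesic flow on $\Gamma_r\backslash T^1\bH$ is ergodic, \cite{Hop39}. Almost every
orbit therefore visits every non-empty open set at arbitrarily late times. Rays with the
same endpoint are asymptotic, so this property depends on the endpoint only. It follows
that generic classes have full Lebesgue measure in the sphere at infinity.
\end{rem}

\begin{thm}[Existence at generic classes]\label{thm:generic}
In Setting~\ref{set:round}, the following are equivalent for a Mukai vector $v$ of rank
$r\geq2$.
\begin{enumerate}
\item Some sheaf with Mukai vector $v$ is stable for some generic class.
\item The vector $v$ is admissible, and no vector obstructs it.
\item Some sheaf with Mukai vector $v$ is stable for all ample classes and all totally
irrational nef classes.
\end{enumerate}
\end{thm}

\begin{thm}[Bogomolov--Gieseker inequality at the boundary]\label{thm:BG}
In Setting~\ref{set:round}, the following holds.
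\begin{enumerate}
\item Given $\eps>0$, there is a finite set $\Sigma_\eps\subset\NS(X)_\bQ/\NS(X)$ such
that $\delta(\sE)>2-\eps$ for every sheaf $\sE$ that is semistable for a generic class and
has $\nu(\sE)\notin\Sigma_\eps$.
\item Every Mukai vector $v$ of rank at least two with $\delta(v)\geq2$ satisfies the
conditions of Theorem~\ref{thm:generic}.
\end{enumerate}
\end{thm}

For fixed $r$ and $c_1$, the values of $\delta$ form an arithmetic progression with step
$1/r$. The second assertion thus shows that the constant $2$ in the first is optimal.

\begin{cor}[Finiteness of rigid bundles]
If $\alpha$ is generic, then up to twist by line bundles there are only finitely many
$\alpha$-stable bundles $\sE$ with $\Ext^1(\sE,\sE)=0$.
\end{cor}

\begin{proof}
Such a bundle is stable for an ample class, and hence simple. Its Mukai vector has
$v^2=-2$, so $\delta(\sE)<1$ and $\nu(\sE)\in\Sigma_{1/2}$. The equation $v^2=-2$ forces
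$(r,c)$ to be primitive, so $\nu(\sE)$ determines $v$. Two $\alpha$-stable bundles with
this Mukai vector have $\chi(\sE,\sE')=2$, so one maps non-trivially to the other. The map
is injective by stability, and an isomorphism because the determinants agree.
\end{proof}

\begin{thm}[Suprema of slopes are not attained]\label{thm:sup}
In Setting~\ref{set:round}, let $\alpha$ be generic and let $\sE$ be $\alpha$-stable of rank
$r\geq2$. Then $\sE$ contains line bundles whose slopes are arbitrarily close to
$\mu_\alpha(\sE)$. In particular, the slopes of the subsheaves of smaller rank have no
maximum.
\end{thm}

\subsection{Proof of Theorem~\ref*{thm:generic}}

If (2) holds, then $\Amp(X)$ is a region, and Theorem~\ref{thm:regions} gives (3). It is
clear that (3) implies (1).

Assume that $\sE$ has Mukai vector $v$ and is stable for a generic class $\alpha$. By
Theorem~\ref{thm:regions}, the vector $v$ is admissible and has a region. Suppose that $u$
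obstructs $v$. Then $\xi_u\neq0$, so $\xi_u^2<0$ and $\xi_u^\perp$ cuts out a hyperplane in
$\bH$.

For $g\in\Gamma_r$, the class $L:=\nu(v)-g\nu(v)$ is integral. The map
$$
T:(r',c',s')\mapsto\operatorname{ch}\bigl(\sO_X(L)\bigr)\cdot(r',gc',s')
$$
is an isometry for the Mukai pairing and preserves ranks. It fixes $v$, because $Tv$ and
$v$ have the same rank, the same class $\nu$ and the same square. Consequently $Tu$
obstructs $v$, and $\xi_{Tu}=g\xi_u$. By Theorem~\ref{thm:regions}, the sheaf $\sE$ is not
stable for any ample class on any of the hyperplanes $(g\xi_u)^\perp$.

Let $h$ be ample. By Fact~\ref{fact:GKP}, the sheaf $\sE$ is stable for $\alpha+th$ whenever
$t>0$ is small. After normalisation, these classes form a geodesic ray ending at $\alpha$.
The unit tangent vectors whose forward geodesic crosses $\xi_u^\perp$ form a non-empty open
subset of $T^1\bH$. Since $\alpha$ is generic, our ray meets one of the hyperplanes
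$(g\xi_u)^\perp$. This is a contradiction. \qed

\subsection{Proof of Theorem~\ref*{thm:BG}}

\subsubsection*{Step 1: The exceptional set}

We may assume that $\eps<1$. Let $U$ be the image of
$\{\xi\in\NS(X)_\bR\mid-2\eps<\xi^2<0\}$ in the torus $\NS(X)_\bR/\NS(X)$. This set is open
and not empty. Let $\Sigma_\eps$ be the set of rational points of the torus outside $U$. It
is invariant under $\Gamma_1$. It contains $0$, because $\NS(X)$ is even.

We use the following theorem of Guivarc'h--Starkov and Muchnik, \cite{GS04, Muc05}, see also
\cite[Sect.~1]{BQ13}. Let $\Gamma\subset\operatorname{SL}_\rho(\bZ)$ be a subgroup whose
Zariski closure is Zariski-connected, semisimple without compact factors, and acts
irreducibly on $\bR^\rho$. Then every infinite, $\Gamma$-invariant subset of
$\bR^\rho/\bZ^\rho$ is dense.

By Borel's density theorem, the elements of determinant one in $\Gamma_1$ are Zariski-dense
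in $\operatorname{SO}(1,\rho-1)$. Since $\rho\geq3$, the theorem applies. The set
$\Sigma_\eps$ misses $U$, and is therefore finite.

\subsubsection*{Step 2: The inequality}

Let $\alpha$ be generic, and let $\sE$ be $\alpha$-stable with
$\nu(\sE)\notin\Sigma_\eps$. Then $r:=\rank\sE\geq2$, and there is a line bundle $\sL$ such
that $\xi:=\nu(\sE)-c_1(\sL)$ satisfies $-2\eps<\xi^2<0$. The vector $u:=v(\sL)$ has
$u^2=-2$ and $\delta(u)=0$. By Theorem~\ref{thm:generic} it does not obstruct $v(\sE)$, so
$$
0\leq\langle u,v(\sE)\rangle=r\bigl(\delta(\sE)-2-\tfrac12\xi^2\bigr).
$$
This gives $\delta(\sE)>2-\eps$.

If $\sE$ is only $\alpha$-semistable, choose a Jordan--H\"older filtration,
\cite[Cor.~2.28]{GKP16}. Its factors are $\alpha$-stable. They all have the same class
$\nu$ as $\sE$, because $\alpha$ is totally irrational. By \eqref{eq:delta}, the number
$\delta(\sE)$ is a weighted average of their discriminants, and the inequality follows.

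\subsubsection*{Step 3: Existence}

If $\delta(v)\geq2$, then $v^2>0$ and $v$ is admissible. Let $u$ have rank $r'>0$, with
$\xi_u^2\leq0$. Equation~\eqref{eq:pair} gives $\langle u,v\rangle\geq rr'\delta(u)$. The
right side is non-negative if $u^2\geq-2$, and at least $2$ if $u^2=0$. No vector can
therefore obstruct $v$. \qed

\subsection{Proof of Theorem~\ref*{thm:sup}}

Choose an ample class $\xi\in\nu(\sE)+\NS(X)$ with $\xi^2>2\delta(\sE)$. For
$g\in\Gamma_r$, there is a line bundle $\sL_g$ with $\nu(\sE)-c_1(\sL_g)=g\xi$. By
\eqref{eq:pair},
$$
\chi(\sL_g,\sE)=r\bigl(2+\tfrac12\xi^2-\delta(\sE)\bigr)>0 .
$$
Since $\mu_\alpha(\sE)-\mu_\alpha(\sL_g)=\alpha\cdot g\xi>0$, we have $\Hom(\sE,\sL_g)=0$.
By Serre duality, $\sL_g$ embeds into $\sE$.

It remains to see that $\alpha\cdot g\xi$ becomes arbitrarily small. The function
$\beta\mapsto\log(\alpha\cdot\beta)$ is a Busemann function on $\bH$. It is $1$-Lipschitz
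and tends to $-\infty$ along any ray ending at $\alpha$. Since $\alpha$ is generic, such a
ray comes within distance one of the $\Gamma_r$-orbit of $\xi/\sqrt{\xi^2}$ at arbitrarily
late times. \qed

\section{The Apollonian gasket}\label{sec:gasket}

Start with four disjoint, mutually tangent, round open discs on the two-sphere. Any disc in
such a quadruple can be exchanged for the second disc that is tangent to the remaining
three. The discs obtained by repeated exchanges form the \emph{Apollonian packing}. They are
pairwise disjoint and their union is dense, see \cite{GLMWY05}. The complement of the union
is the \emph{Apollonian gasket}. Its Hausdorff dimension is approximately $1.3057$,
\cite{McM98}. In particular, the gasket contains points that lie on none of the boundary
circles.

\begin{thm}[Apollonian bundle]\label{thm:gasket}
There exist a projective K3 surface $X$ of Picard number four without smooth rational curves
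and a bundle $\sE$ of rank two with the following properties. Let $S$ be the two-sphere of
rays in the boundary of $\Mov(X)$.
\begin{enumerate}
\item The rays in $S$ for which $\sE$ is semistable form the Apollonian gasket.
\item The rays in $S$ for which $\sE$ is stable are the points of the gasket that lie on none
of the boundary circles.
\end{enumerate}
In particular, $\Stab(\sE)$ meets the boundary of $\Mov(X)$, and each of its points on that
boundary is a limit of ample classes for which $\sE$ is not semistable.
\end{thm}

\subsection{Proof of Theorem~\ref*{thm:gasket}}

\subsubsection*{Step 1: The surface}

Consider a real vector space with basis $e_1,\dots,e_4$, where $e_i^2=-6$ and
$e_i\cdot e_j=6$ for $i\neq j$. The signature is $(1,3)$. Set
$$
\Lambda:=\Bigl\{\tfrac12\sum a_ie_i\Bigm| a_i\in\bZ,\ \sum a_i\text{ even}\Bigr\}
\quad\text{and}\quad h:=\tfrac12\sum e_i .
$$
Then $h^2=12$ and $h\cdot e_i=6$. Every $y=\frac12\sum a_ie_i\in\Lambda$ satisfies
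\begin{equation}\label{eq:six}
y^2=\tfrac32\Bigl(\bigl(\textstyle\sum a_i\bigr)^2-2\sum a_i^2\Bigr)\in6\bZ
\quad\text{and}\quad h\cdot y=3\sum a_i\in6\bZ .
\end{equation}
Every even lattice of signature $(1,\rho-1)$ with $\rho\leq10$ is the N\'eron--Severi lattice
of a projective K3 surface, \cite[Cor.~2.9]{Mor84}. Choose $X$ with $\NS(X)\cong\Lambda$.
There are no classes of square $-2$, so all effective classes have non-negative square.
Changing the sign of the isomorphism if necessary, we may assume that $h$ is ample.

\subsubsection*{Step 2: The bundle}

Neither $e_1$ nor $-e_1$ is effective, and $\chi(\sO_X(-e_1))=-1$. There is thus a non-split
extension
$$
0\to\sO_X\to\sE\to\sO_X(e_1)\to0 .
$$
For a line bundle $\sL$, write $x(\sL):=e_1-2c_1(\sL)=2\bigl(\nu(\sE)-\nu(\sL)\bigr)$.

If $\sL\subset\sE$, then either $\sL\subseteq\sO_X$, or $\sL$ embeds as a proper subsheaf of
$\sO_X(e_1)$. In the first case, $x(\sL)=e_1+2D$ with $D$ effective. In the second case,
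$x(\sL)=-e_1+2D$ with $D$ effective and non-zero. By \eqref{eq:six}, we have
$h\cdot x(\sL)\geq6$ in both cases. So $\sE$ is $h$-stable.

\subsubsection*{Step 3: The subsheaves}

Set
$$
\mathcal W:=\{x\in e_1+2\Lambda\mid x^2=-6,\ h\cdot x>0\}.
$$
If $x=x(\sL)\in\mathcal W$, then $\chi(\sL,\sE)=4+(e_1^2+x^2)/4=1$. By $h$-stability,
$\Hom(\sE,\sL)=0$. It follows that $\sL$ embeds into $\sE$.

Conversely, let $\sL\subset\sE$ be saturated of rank one. Then $\sL$ is a line bundle, and
the quotient is a twist of the ideal sheaf of a finite scheme, say of length $\ell$. From
$c_2(\sE)=0$ we obtain $x(\sL)^2=-6+4\ell$. By \eqref{eq:six}, $\ell$ is divisible by $3$. So
$x(\sL)$ either lies in $\mathcal W$, or has positive square and is ample.

For $x^2<0$, let $D_x\subset S$ be the round open disc of rays that are negative on $x$. We
have shown that the rays in $S$ for which $\sE$ is semistable or stable form the sets
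$$
S\setminus\bigcup_{x\in\mathcal W}D_x\quad\text{and}\quad
S\setminus\bigcup_{x\in\mathcal W}\overline{D_x},
$$
respectively.

\subsubsection*{Step 4: The packing}

For $x^2=x'^2=-6$, recall that the boundary circles of $D_x$ and $D_{x'}$ cross if and only if
$|x\cdot x'|<6$. The discs are disjoint only if $x\cdot x'\geq6$. The discs $D_{e_i}$ are
disjoint and mutually tangent. Let $\mathcal P$ be the Apollonian packing that they generate.
In terms of vectors, an exchange replaces $x_4$ by $2(x_1+x_2+x_3)-x_4$. This preserves the
square and the class modulo $2\Lambda$. Since $e_i-e_j\in2\Lambda$, all discs of $\mathcal P$
have the form $D_x$ with $x\in e_1+2\Lambda$ and $x^2=-6$. If $x$ is none of the $e_i$, then
$x\cdot e_i\geq6$ for all $i$, so $h\cdot x>0$. All discs of $\mathcal P$ therefore come from
$\mathcal W$.

\subsubsection*{Step 5: Conclusion}

It remains to show that for every $x\in\mathcal W$, the disc $D_x$ is contained in a disc of
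$\mathcal P$. If $x,x'\in\mathcal W$, then $\frac12(x+x')\in\Lambda$ has square
$\frac12(x\cdot x'-6)$. By \eqref{eq:six}, we have $x\cdot x'\equiv6\pmod{12}$, so the
boundary circles do not cross. In the round metric centred at $h$, both discs are smaller than
a hemisphere. They are therefore disjoint or nested.

Suppose that $D_x$ lies in no disc of $\mathcal P$. Each disc of $\mathcal P$ then lies inside
$D_x$ or is disjoint from it, and both cases occur because the packing is dense. Any two
quadruples in the construction of $\mathcal P$ are connected by a chain of exchanges, so one
quadruple contains discs of both kinds. One of its discs, say $D$, is then separated from two
others by the circle $\partial D_x$. It touches these two discs in two distinct points, which
must lie on $\partial D_x$. Circles that share two points without crossing are equal, so
$D=D_x$ or $D=D_{-x}$. The first case is excluded by assumption, and the second because
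$h\cdot(-x)<0$.

This proves both assertions. The final statement follows because the packing is dense in $S$
and $\SStab(\sE)$ is closed. \qed

\begin{rem}[Theorem~\ref{thm:baire} cannot be strengthened]\label{rem:tangent}
The tangent bundle of this surface is stable for all ample classes, \cite[Sect.~9.4]{Huy16}.
The set $W(\mathscr T_X)$ thus consists of non-zero rational nef classes, and $\mathscr T_X$ is
stable at every irrational ray of $S$. The rational rays are dense in $S$, because $e_1+e_2$ is
isotropic. Each is spanned by the fibre of an elliptic fibration, whose relative tangent sheaf
has degree zero on the fibre. So $\mathscr T_X$ is not stable at any rational ray, and
stability is open at no irrational ray of $S$.
\end{rem}

\end{document}
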